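\documentclass[a4paper,12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}

\newcommand{\w}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{On Hilbert's Fourteenth Problem for the additive group \\
in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over every field of positive characteristic, we construct a triangular action
of the additive group on $\A^5$ whose ring of invariants is not finitely
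generated. This ring is the extended symbolic Rees algebra of a polynomial
space curve defined over the prime field. Thus Cowsik's question also has a
negative answer in three variables over every finite field.
\end{abstract}

\section{Introduction}

Let $k$ be a field and write $k^{[n]}$ for a polynomial ring in $n$ variables
over $k$. Hilbert's Fourteenth Problem for the additive group asks whether the
ring of invariants of an algebraic action of $\G_a$ on $\A^n_k$ must be
finitely generated. In ring-theoretic terms: if $\phi$ is an exponential map on
$A=k^{[n]}$, is $A^{\phi}$ an affine $k$-algebra?

For $n\le 3$ the answer is affirmative, by a theorem of Oscar Zariski
(\cite{Z}). In characteristic zero, counter-examples are due to Paul Roberts for
$n=7$ (\cite{R2}), Gene Freudenburg for $n=6$ (\cite{F}), and Daniel Daigle and
Gene Freudenburg for $n=5$ (\cite{DF}). In positive characteristic there are
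counter-examples for larger groups. The first were given by Masayoshi Nagata
(\cite{N}), and Burt Totaro found examples over finite fields, for $\G_a^3$ in
$18$ variables and $\G_a^4$ in $16$ variables (\cite{T1}). But the examples
for $\G_a$ itself do not carry over. Kazuhiko Kurano (\cite{K}) and
Emilie Dufresne and Andreas Maurischat (\cite{DM}) proved that their
characteristic $p$ analogues have finitely generated invariants. To our
knowledge, the following question has remained open for every $p$.

\medskip

\noindent
{\bf Question.} Let $k$ be a field of characteristic $p>0$. Is the ring of
invariants of every exponential map on $k^{[n]}$ finitely generated?

\medskip

In Section 3 we answer it negatively for every such field and every $n\ge5$
(Theorem \ref{main}). We do not decide the case $n=4$, and our actions are not
linear.

A relative of our example is the threefold $x^my+z^{p^e}+t+t^{sp}=0$ of Teruo Asanuma
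(\cite{A}), which Neena Gupta showed to be a counter-example to the
Cancellation Problem (\cite{G}). It is built from a polynomially parametrised
plane curve, and it is the quotient of $\A^4$ by a translation of the parameter
(Remark \ref{asa}). Our example arises in the same way from a singular polynomial
curve in $\A^3$. We study the invariants through the grading
in which $x$ has weight $-1$, and then pass to a homogeneous model; similar
steps occur in \cite{G}. Here the
model is a cone over sixteen points of $\bP^2$.

Two ideas are borrowed. Replacing a union of lines by an irreducible
curve with the same branches, and relating symbolic Rees algebras to Hilbert's
problem, go back to Roberts (\cite{R1}, \cite{R2}; see also \cite{KM} for
monomial curves). Over $\overline{\bF}_p$, where line bundles of degree zero on
curves are torsion, we follow Totaro (\cite{T2}), who used a normal bundle of
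order $p$ and a first-order obstruction to produce a curve no multiple of which
moves. His curve lies on a blow-up of $\bP^1\times\bP^1$. We need a plane curve
having the same multiplicity at all the points blown up, and we give a separate
construction with full proofs.

We record two consequences. R.~C.~Cowsik asked whether the symbolic Rees
algebra of a prime ideal in a regular ring is Noetherian (\cite{C}). Over
finite fields, Akiyoshi Sannai and Hiromu Tanaka gave a counter-example in
twelve variables (\cite{ST}). We obtain one in three variables, the least
possible number (Corollary \ref{cow}). Vladimir Popov proved that every
non-reductive group acts on some affine variety with non-finitely generated
invariants (\cite{P}). We show that the variety can be taken to be an affine
space (Corollary \ref{red}).

\section{Preliminaries}

{\bf Definition.}
An {\it exponential map} on a $k$-algebra $A$ is the comorphism
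$\phi:A\to A[U]$ of an action of $\G_a$ on $\operatorname{Spec}A$. Its ring of
invariants is $A^{\phi}=\{a\in A\mid\phi(a)=a\}$. An exponential map on
$k[X_1,\dots,X_n]$ is {\it triangular} if
$\phi(X_i)-X_i\in k[X_1,\dots,X_{i-1},U]$ for every $i$.

\medskip

\noindent
{\bf Definition.}
Let $(I_m)_{m\ge0}$ be a decreasing sequence of ideals in a Noetherian ring,
with $I_0=(1)$ and $I_iI_j\subseteq I_{i+j}$. We call it {\it bounded} if there
is an integer $r\ge1$ such that
\begin{equation}\label{bdd}
I_m=\sum_{j=1}^{r}I_jI_{m-j}\qquad\text{for all } m>r.
\end{equation}
This holds if and only if $\bigoplus_{m\ge0}I_m$ is a finitely generated
algebra over $I_0$.

\medskip

Write $y=(y_1,y_2,y_3)$ and $z=(z_1,z_2,z_3)$. For a non-constant
$\gamma=(\gamma_1,\gamma_2,\gamma_3)\in k[t]^3$ and $m\ge0$, set
$$
I_m(\gamma)=\{f\in k[z]\mid f(\gamma(t)+y)\in (y)^mk[t,y]\},
$$
and set $I_m(\gamma)=k[z]$ for $m<0$. Consider the ring
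$$
A=k[x,t,y,z]/(xy_i+\gamma_i(t)-z_i;\ i=1,2,3)=k[x,t,y]=k^{[5]}.
$$
It carries the triangular exponential map $\phi_\gamma$ given by
\begin{equation}\label{phi}
x\mapsto x,\qquad t\mapsto t+xU,\qquad
y_i\mapsto y_i-\frac{\gamma_i(t+xU)-\gamma_i(t)}{x}.
\end{equation}
We denote its ring of invariants by $B(\gamma)$.

\begin{lem}\label{inv}
We have
$$
B(\gamma)=A\cap k[x,x^{-1},z]=\bigoplus_{m\in\bZ}I_m(\gamma)\,x^{-m}.
$$
If $B(\gamma)$ is finitely generated over $k$, then $(I_m(\gamma))$ is bounded.
\end{lem}

\begin{proof}
On $A[x^{-1}]=k[x,x^{-1},z][t]$, the map $\phi_\gamma$ fixes $x$ and $z$ and
translates $t$ by $xU$. This gives the first equality. Grade $A[x^{-1}]$ by
$$
\w(x)=-1,\quad \w(y_i)=1,\quad \w(t)=0,\quad \w(z_i)=0.
$$
Both $A$ and $k[x,x^{-1},z]$ are graded subrings. For $f\in k[z]$ and $m \ge 0$,
the element $x^{-m}f(\gamma(t)+xy)$ lies in $A$ exactly when
$f\in I_m(\gamma)$. This gives the second equality.

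Suppose that $B(\gamma)$ has finitely many homogeneous generators, of weights
at most $r$, where $r\ge1$. A monomial of weight $m>r$ in these generators has
a factor of weight $j$ with $1\le j\le r$. Hence (\ref{bdd}) holds.
\end{proof}

\begin{rem}\label{asa}
{\em
(1) Let $P=I_1(\gamma)$, the prime ideal of the image of $\gamma$. Then
$I_m(\gamma)$ is the symbolic power $P^{(m)}$. Indeed,
$k[z]_P\to k(t)[z]_{(z-\gamma(t))}$ is a flat local homomorphism of regular
local rings with regular closed fibre. So a regular system of parameters of
the first ring extends to one of the second, and orders of vanishing are
preserved.

(2) Suppose instead that $\gamma=(\gamma_1,\gamma_2)$ maps $\A^1$
isomorphically onto a plane curve $f=0$, say $t=h(\gamma(t))$. Put
$z_i=\gamma_i(t)+x^my_i$. Then
$$
k[x,t,y_1,y_2]=k[x,z_1,z_2,f(z)/x^m]\,[w],\qquad w=(t-h(z))/x^m,
$$
and the translation $t\mapsto t+x^mU$ fixing $x$ and $z$ sends $w$ to $w+U$.
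For a Segre--Nagata line $f$, its ring of invariants is the ring studied in
\cite{A} and \cite{G}.
}
\end{rem}

The next lemma provides the passage to a homogeneous model. Let
$q_1,\dots,q_{16}\in k^3$ represent distinct points of $\bP^2$. Let $J_m$ be
the ideal of $k[z]$ spanned by the forms having multiplicity at least $m$ at
each of these points. Equivalently,
$$
J_m=\{f\in k[z]\mid f(\tau q_i+y)\in (y)^mk[\tau,y]\ \text{ for all } i\}.
$$

\begin{lem}\label{cone}
Let $k$ be algebraically closed and $a\in k^3$. Suppose that
$\gamma^{-1}(a)=\{c_1,\dots,c_{16}\}$ and
$$
\gamma(c_i+\tau)\equiv a+\tau q_i \pmod{\tau^{16}}\qquad(1\le i\le16).
$$
If $(I_m(\gamma))$ is bounded, then so is $(J_m)$.
\end{lem}

\begin{proof}
We may assume that $a=0$. Put $\widehat R=k[[z]]$. For an arc
$\alpha\in(\tau k[[\tau]])^3$, put
$$
K_m(\alpha)=\{f\in\widehat R\mid f(\alpha(\tau)+y)\in(y)^mk[[\tau,y]]\}.
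$$
The ideal $I_m(\gamma)$ is the kernel of the homomorphism
$k[z]\to k[t,y]/(y)^m$ sending $z$ to $\gamma(t)+y$. Its target is a finite
$k[z]$-module, because $\gamma$ is non-constant and the $y_i$ are nilpotent.
The completion of this module at the origin is the product, over the points
$t=c_i$, of the rings $k[[\tau,y]]/(y)^m$. Completion is exact on finite
modules, and the same reasoning applies to $J_m$. Therefore
$$
I_m(\gamma)\widehat R=\bigcap_iK_m(\gamma(c_i+\tau)),\qquad
J_m\widehat R=\bigcap_iK_m(\tau q_i).
$$

For $d\ge16$, a form of degree $d$ can take arbitrary values at
$q_1,\dots,q_{16}$. Choose a triple $\Phi_d$ of such forms so that
$\Phi_d(q_i)$ is the coefficient of $\tau^d$ in $\gamma(c_i+\tau)$. Then
$\Phi(z)=z+\sum_{d\ge16}\Phi_d(z)$ defines an automorphism of $\widehat R$, and
$\Phi(\tau q_i)=\gamma(c_i+\tau)$. The substitution
$$
y\mapsto\Phi(\tau q_i+y)-\Phi(\tau q_i)
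$$
is an automorphism of $k[[\tau,y]]$ preserving $(y)$. Hence
$f\mapsto f\circ\Phi$ carries $I_m(\gamma)\widehat R$ onto $J_m\widehat R$ for
every $m$.

Thus (\ref{bdd}) for $(I_m(\gamma))$ implies (\ref{bdd}) for
$(J_m\widehat R)$. A homogeneous ideal of $k[z]$ is determined by its extension
to $\widehat R$, so (\ref{bdd}) holds for $(J_m)$.
\end{proof}

The following two results will be needed only for Corollary \ref{red}. The
first is due to M.~Nagata and W.~Haboush (\cite{N2}, \cite{H}), and the second
to S.~Goto, K.~Nishida and K.~Watanabe (\cite{GNW}).

\begin{thm}\label{known}
\begin{enumerate}
\item[\rm(i)] If a reductive group over an algebraically closed field acts on
an affine variety, then the ring of invariants is finitely generated.
\item[\rm(ii)] In characteristic zero, the symbolic Rees algebra of the ideal
of the curve $(t^{25},t^{29},t^{72})$ is not finitely generated.
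\end{enumerate}
\end{thm}

\section{Main Theorem}

Most of this section is devoted to finding sixteen points for which $(J_m)$ is
not bounded. Up to and including Lemma \ref{curve}, we take
$k=\overline{\bF}_p$.

Let $E\subset\bP^2$ be a smooth ordinary cubic, and let $L$ be a line meeting
$E$ in three distinct points. The quartic $C=E\cup L$ is reduced and connected,
it has three nodes, and its dualising sheaf is $\cO_C(1)$. Let $\Pic^0(C)$ be
the group of line bundles of degree zero on both components. The restriction
$\Pic^0(C)\to\Pic^0(E)$ is surjective with kernel $(k^*)^2$, and the $p$-th
power map is bijective on this kernel. Since $E$ is ordinary, we can therefore
fix $N\in\Pic^0(C)$ such that both $N$ and $N|_E$ have order $p$. We also fix a
global generator $\sigma$ of $N^{-p}$.

We shall use the following observation several times.

\medskip

\noindent
$(*)$ {\it If a line bundle on $C$ has degree at most $2$ on $L$, then a
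section which vanishes identically on $E$ is zero.}

\medskip

\noindent
Indeed, its restriction to $L$ vanishes at the three nodes.

\begin{lem}\label{frob}
\begin{enumerate}
\item[\rm(i)] $H^0(C,N^{-j})$ is zero if $p\nmid j$, and is $k\sigma^{j/p}$ if
$p\mid j$.
\item[\rm(ii)] For every $e\ge0$, the $p^e$-th power map
$F^e:H^1(C,N^{-1})\to H^1(C,N^{-p^e})$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $p\nmid j$, then $N^{-j}|_E$ is non-trivial of degree zero, and $(*)$
applies. If $p\mid j$, use $H^0(C,\cO_C)=k$.

(ii) We may assume that $e\ge1$. For a line bundle $M$ on $C$ there is an exact
sequence
$$
H^0(E,M)\oplus H^0(L,M)\to\bigoplus_{u\in E\cap L}M|_u\to H^1(C,M)\to
H^1(E,M)\oplus H^1(L,M).
$$
These sequences are compatible with $p$-th powers. Trivialise $N^{-1}$, and
hence its powers, on $L$. This identifies the second term with $k^3$.

For $M=N^{-1}$, the groups $H^0(E,M)$, $H^1(E,M)$ and $H^1(L,M)$ vanish. Hence
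$H^1(C,N^{-1})=k^3/k(1,1,1)$. For $M=N^{-p^e}\cong\cO_C$, a global generator
spans both $H^0(E,M)$ and $H^0(L,M)$. So the image of the first map is again
$k(1,1,1)$, and $k^3/k(1,1,1)$ embeds in $H^1(C,M)$. In these terms $F^e$
raises each coordinate to the power $p^e$, and this map is injective on
$k^3/k(1,1,1)$.
\end{proof}

The line bundle $\cO_C(4)\otimes N^{-1}$ has degree $12$ on $E$ and degree $4$
on $L$. Suppose that $s$ is a section of it with sixteen distinct zeros, none
at a node. Let $S$ be the blow-up of $\bP^2$ at these points, $H$ the pull-back
of a line, and $\Delta$ the sum of the exceptional curves. We identify $C$, $E$
and $L$ with their strict transforms, and write $\cI$ for the ideal sheaf of
$C$ in $S$. Then
$$
C\sim4H-\Delta,\qquad \cO_S(C)|_C\cong N,\qquad \cI^j/\cI^{j+1}\cong N^{-j}.
$$

Cover a neighbourhood of $C$ by affine open sets $V_\alpha$ on which $\sigma$
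lifts to a generator $\sigma_\alpha$ of $\cI^p$. Write
\begin{equation}\label{eps}
\sigma_\alpha=(1+\epsilon_{\alpha\beta})\sigma_\beta,\qquad
\epsilon_{\alpha\beta}\in\cI(V_\alpha\cap V_\beta).
\end{equation}
Modulo $\cI^2$, the $\epsilon_{\alpha\beta}$ form a cocycle. Its class
$\eta\in H^1(C,N^{-1})$ does not depend on the lifts.

\begin{lem}\label{eta}
There exists a section $s$ as above for which $\eta\neq0$.
\end{lem}

\begin{proof}
We first show that $\cO_C(4)\otimes N^{-1}$ is very ample. Let $Z\subset C$ be
a subscheme of length two, with ideal sheaf $\mathfrak a$. The group
$H^1(C,\mathfrak a(4)\otimes N^{-1})$ is dual to
$\Hom(\mathfrak a,\cO_C(-3)\otimes N)$. On each component of $C$, such a
homomorphism induces a map from a line bundle of degree at least $-2$ to one
of degree at most $-3$. Hence it is zero, and very ampleness follows. By
Bertini's theorem, a general section $s$ has sixteen distinct zeros, none at a
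node.

Next we compute $\eta$ for such an $s$. Choose local generators $\nu_\alpha$ of
$N^{-1}$ and write $\sigma=h_\alpha\nu_\alpha^p$. The ratios $h_\alpha/h_\beta$
are $p$-th powers, so the forms $dh_\alpha/h_\alpha$ glue to a K\"ahler form
$\omega\in H^0(C,\Omega_C)$, which does not depend on $s$. It is non-zero at
the generic point of $E$. For otherwise each $h_\alpha|_E$ would be a $p$-th
power, and $\sigma|_E$ would be the $p$-th power of a generator of
$N^{-1}|_E$.

As $C$ is reduced, its conormal sequences in $\bP^2$ and in $S$ are exact:
$$
0\to\cO_C(-4)\to\Omega_{\bP^2}|_C\to\Omega_C\to0,
$$
$$
0\to N^{-1}\to\Omega_S|_C\to\Omega_C\to0.
$$
Let $\partial$ and $\partial_S$ denote their connecting maps. Pull-back of
forms maps the first sequence to the second. It is the identity on $\Omega_C$
and, up to a non-zero scalar, multiplication by $s$ on $\cO_C(-4)$. Thus
$\partial_S\omega$ is a non-zero scalar multiple of $s\cdot\partial\omega$.

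Lift $\nu_\alpha$ to a local equation $\tilde\nu_\alpha$ of $C$ in $S$, lift
$h_\alpha$ to a unit $\tilde h_\alpha$, and take
$\sigma_\alpha=\tilde h_\alpha\tilde\nu_\alpha^p$. The forms
$d\tilde h_\alpha/\tilde h_\alpha$ lift $\omega$. By (\ref{eps}), their
differences are $d\epsilon_{\alpha\beta}/(1+\epsilon_{\alpha\beta})$. Hence
$\partial_S\omega=\pm\eta$. It remains to show that
$s\cdot\partial\omega\ne0$ for general $s$.

We have $\chi(\cO_C(1)\otimes N)=2$. Choose a non-zero section $\psi$ of this
bundle. By $(*)$, it does not vanish identically on $E$, so $\psi\omega\neq0$.
The Euler sequence embeds $\Omega_{\bP^2}(1)|_C\otimes N$ in $N^{\oplus3}$,
which has no non-zero section by Lemma \ref{frob} (i). Twisting the first
conormal sequence by $\cO_C(1)\otimes N$, we conclude that
$$
\psi\cdot\partial\omega=\partial(\psi\omega)\neq0\quad\text{in }
H^1(C,\cO_C(-3)\otimes N).
$$
This space is dual to $H^0(C,\cO_C(4)\otimes N^{-1})$. Hence
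$s\psi\cdot\partial\omega\neq0$ for all $s$ outside a hyperplane, and the lemma
follows.
\end{proof}

From now on we fix $s$ as in Lemma \ref{eta}. The next lemma is the heart of
the argument. It is a version of Totaro's obstruction (\cite{T2}).

\begin{lem}\label{move}
For every $m\ge1$, each section of $\cO_S(mC)$ vanishes identically on $E$.
\end{lem}

\begin{proof}
Suppose that some section does not. Since $N^m$ has degree zero on each
component, this section has no zero on $E$. It is then non-zero at the nodes,
so it has no zero on $L$ either. Divide the canonical section of $\cO_S(mC)$ by
it. We get a regular function $g$ on a neighbourhood of $C$ which generates
$\cI^m$. We may assume that $g$ is defined on every $V_\alpha$.

For an integer $n=p^en'\ge1$ with $p\nmid n'$, put
$$
\lambda(n)=pn+p^e.
$$
The exact power of $p$ dividing $\lambda(n)$ is $p^e$. So $\lambda(n)$
determines $e$, and then $n$; that is, $\lambda$ is injective. By (\ref{eps}),
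\begin{equation}\label{diff}
\sigma_\alpha^n-\sigma_\beta^n
=\sigma_\beta^n\big((1+\epsilon_{\alpha\beta}^{p^e})^{n'}-1\big)
\equiv n'\sigma_\beta^n\,\epsilon_{\alpha\beta}^{p^e}
\pmod{\cI^{\lambda(n)+1}}.
\end{equation}
These differences lie in $\cI^{\lambda(n)}$. Their class in
$H^1(C,N^{-\lambda(n)})$ is $n'\sigma^nF^e(\eta)$, which is non-zero by Lemma
\ref{frob} (ii) and Lemma \ref{eta}.

For a non-zero polynomial $Q=\sum_{n\ge1}b_nT^n\in k[T]$, let $\mu(Q)$ be the
least value of $\lambda(n)$ with $b_n\ne0$. Call a pair $(Q,j)$ an
{\it approximation} if
$$
p\deg Q<j\le\mu(Q)\qquad\text{and}\qquad
g-Q(\sigma_\alpha)\in\cI^j\ \text{ for all }\alpha.
$$
The class of $g$ in $H^0(C,N^{-m})$ is non-zero. By Lemma \ref{frob} (i), we
have $p\mid m$ and this class is $b\sigma^{m/p}$ with $b\ne0$. Thus
$(bT^{m/p},m+1)$ is an approximation.

Let $(Q,j)$ be an approximation with $j<\mu(Q)$. By (\ref{diff}), the functions
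$g-Q(\sigma_\alpha)$ agree modulo $\cI^{j+1}$ on overlaps. Hence they define a
section of $N^{-j}$. If this section is zero, then $(Q,j+1)$ is an
approximation. Otherwise $p\mid j$, and the section is $b\sigma^{j/p}$ with
$b\neq0$. Since $\lambda(j/p)\ge j+1$, the pair $(Q+bT^{j/p},j+1)$ is then an
approximation.

At each such step $j$ increases and $\mu(Q)$ does not. So we reach an
approximation with $j=\mu(Q)$. There is exactly one $n$ with $b_n\ne0$ and
$\lambda(n)=j$. Therefore
$$
\big(g-Q(\sigma_\beta)\big)-\big(g-Q(\sigma_\alpha)\big)\equiv
b_n(\sigma_\alpha^n-\sigma_\beta^n)\pmod{\cI^{j+1}}.
$$
The left side is a coboundary in $\cI^j/\cI^{j+1}$, whereas the class of the
right side is non-zero. This contradiction proves the lemma.
\end{proof}

\begin{prop}\label{points}
For the sixteen zeros of $s$, the sequence $(J_m)$ is not bounded.
\end{prop}

\begin{proof}
Forms of degree $d$ in $J_m$ correspond to sections of $\cO_S(dH-m\Delta)$,
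compatibly with products. Call such a section {\it good} if it does not vanish
identically on $E$. Since $(dH-m\Delta)\cdot E=3(d-4m)$, a good section has
$d\ge4m$. By Lemma \ref{move}, a good section with $m\ge1$ has
\begin{equation}\label{gap}
d-4m\ge1.
\end{equation}

We claim that for every $m\ge1$ there is a good section with $d=4m+2$. Consider
the exact sequence
$$
0\to\cO_S(2H+(m-1)C)\to\cO_S(2H+mC)\to\cO_C(2)\otimes N^m\to0.
$$
The group $H^1(C,\cO_C(2)\otimes N^m)$ is dual to
$H^0(C,\cO_C(-1)\otimes N^{-m})=0$. Also $H^1(S,\cO_S(2H))=0$. By induction,
$H^1(S,\cO_S(2H+mC))=0$ for all $m\ge0$. Hence every section of
$\cO_C(2)\otimes N^m$ lifts to $S$. This bundle has Euler characteristic $6$,
so it has a non-zero section. By $(*)$, any lift of that section is good. The
claim follows.

Suppose that $(J_m)$ satisfies (\ref{bdd}), and take $m=3r$. Applying
(\ref{bdd}) repeatedly, we write a good section of degree $4m+2$ as a sum of
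products $f_1\cdots f_\ell$. Here $f_i$ is a form of degree $d_i$ in $J_{m_i}$,
with
$$
1\le m_i\le r,\qquad \sum_i m_i=m,\qquad \sum_i d_i=4m+2.
$$
At least one of these products is good, and then each of its factors is good.
By (\ref{gap}),
$$
2=\sum_i(d_i-4m_i)\ge\ell\ge3,
$$
which is absurd.
\end{proof}

We now realise the cone over these points on a curve defined over $\bF_p$. The
points themselves need not be defined over $\bF_p$, because the singularity
may be placed at a closed point with a larger residue field.

\begin{lem}\label{curve}
Let $q_1,\dots,q_{16}\in k^3$ represent distinct points of $\bP^2$. Then there
exist $\gamma\in\bF_p[t]^3$ and $a\in k^3$ satisfying the conditions on
$\gamma^{-1}(a)$ and $\gamma(c_i+\tau)$ in Lemma \ref{cone}.
\end{lem}

\begin{proof}
Choose a finite field $k_0\subset k$ containing the coordinates of all the
$q_i$. Enlarging it, we can find $c_1,\dots,c_{16}\in k_0$, each generating
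$k_0$ over $\bF_p$, whose minimal polynomials $\pi_1,\dots,\pi_{16}$ are
distinct. Put $a=(c_1,0,0)$.

As $\pi_i$ is separable, $t\mapsto c_i+\tau$ gives an isomorphism
$\bF_p[t]/(\pi_i^{16})\cong k_0[\tau]/(\tau^{16})$. By the Chinese Remainder
Theorem, we can choose $\gamma_1$ and $\gamma_2\neq0$ in $\bF_p[t]$ satisfying
the required congruences. Choose $\gamma_3$ in the same way, with the further
condition that $\gamma_3\equiv1$ modulo each irreducible factor of $\gamma_2$
other than the $\pi_i$. The congruences show that $\gamma$ is non-constant.

Suppose that $\gamma(c)=a$ for some $c\in k$. Then
$\gamma_2(c)=\gamma_3(c)=0$, so $c=\theta(c_i)$ for some $i$ and some
automorphism $\theta$ of $k_0$. Now
$$
c_1=\gamma_1(c)=\theta(\gamma_1(c_i))=\theta(c_1).
$$
Hence $\theta$ is the identity, and $c=c_i$.
\end{proof}

\begin{thm}\label{main}
For every prime $p$ there exists $\gamma\in\bF_p[t]^3$ with the following
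property. Over any field $k$ of characteristic $p$, the ring of invariants
$B(\gamma)$ of the exponential map {\rm(\ref{phi})} on $k^{[5]}$ is not
finitely generated. Consequently, for every $n\ge5$, the ring $k^{[n]}$ has a
triangular exponential map whose ring of invariants is not finitely generated.
\end{thm}

\begin{proof}
Apply Lemma \ref{curve} to the points of Proposition \ref{points}. Over
$\overline{\bF}_p$, the sequence $(I_m(\gamma))$ is not bounded, by Lemma
\ref{cone}. So $B(\gamma)$ is not finitely generated over $\overline{\bF}_p$,
by Lemma \ref{inv}.

Let $B_0$ be the ring of invariants over $\bF_p$. It is the kernel of the
linear map $f\mapsto\phi_\gamma(f)-f$, so the ring of invariants over any
extension $k$ is $B_0\otimes_{\bF_p}k$. This ring is finitely generated over
$k$ if and only if $B_0$ is finitely generated over $\bF_p$. The first
assertion follows.

For $n>5$, adjoin $n-5$ invariant variables. The new ring of invariants is a
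polynomial ring over $B(\gamma)$, and it maps onto $B(\gamma)$.
\end{proof}

\begin{cor}\label{cow}
Let $k$ be any field of positive characteristic. Then $k^{[3]}$ has a prime
ideal $P$ of height two for which $\bigoplus_{m\ge0}P^{(m)}$ is not Noetherian.
\end{cor}

\begin{proof}
Take $P=I_1(\gamma)$, with $\gamma$ as in Theorem \ref{main}. If the graded
ring $\bigoplus_{m\ge0}P^{(m)}$ were Noetherian, it would be finitely
generated. By Lemma \ref{inv} and Remark \ref{asa} (1), the ring $B(\gamma)$ is
generated by $x$ and $\bigoplus_{m\ge0}P^{(m)}x^{-m}$. It would then be
finitely generated as well.
\end{proof}

\begin{cor}\label{red}
Let $G$ be a smooth affine algebraic group over an algebraically closed field
$k$ of any characteristic. Then $G$ is reductive if and only if every action
of $G$ on an affine space has a finitely generated ring of invariants.
\end{cor}

\begin{proof}
One implication is Theorem \ref{known} (i). Suppose that the unipotent radical
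$G_u$ is non-trivial. Choose $\gamma$ such that $B(\gamma)$ is not finitely
generated. In positive characteristic use Theorem \ref{main}. In characteristic
zero use Theorem \ref{known} (ii), Lemma \ref{inv} and Remark \ref{asa} (1).

We first construct a $G$-module with functions that can play the roles of $x$
and $t$. Let $M$ be a faithful finite-dimensional $G$-module. Define submodules
by $M_1=M^{G_u}$ and $M_2/M_1=(M/M_1)^{G_u}$; then $M_2\ne M_1$. Let $W'$ be
the module of linear maps $M_2/M_1\to M_2$ whose composite with the projection
to $M_2/M_1$ is a scalar. This scalar is a non-zero invariant linear form $x$
on $W'$. The group $G_u$ acts trivially on $W=\ker x=\Hom(M_2/M_1,M_1)$, but
not on $W'$.

Choose a vector space splitting $W'=W\oplus k$ with last coordinate $x$. Then
$G_u$ acts by
$$
u\cdot(w,x)=(w+x\,c(u),\,x)
$$
for a non-trivial homomorphism $c:G_u\to W$. Let $R$ be the ring of polynomial
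functions on $W'\oplus W^*$, and define $t\in R$ by $t(w,x,\xi)=\xi(w)$. The
residue $\bar t\in R/xR$ is $G$-invariant.

We claim that $\bar t$ is transcendental over $R^G/xR^G\subseteq R/xR$. The
closed subgroup $c(G_u)$ has positive dimension. So it has a
$k((\tau))$-point of the form $\tau^{-e}(w_0+\tau w_1+\cdots)$ with $e\ge1$ and
$w_0\neq0$. Let $f\in R^G$ and $b\in k$. Apply invariance under this point at
$x=b\tau^e$, and then put $\tau=0$. We obtain
$$
f(w+bw_0,0,\xi)=f(w,0,\xi).
$$
The functions invariant under translation by $kw_0$ form an algebraically
closed subring of $R/xR$ which does not contain $\bar t$. This proves the
claim.

Now put $A'=R[y]$ and $z_i=\gamma_i(t)+xy_i$. Extend the action of $G$ to
$A'[x^{-1}]=R[x^{-1}][z]$ by fixing $z$. Since $t$ is invariant modulo $x$, the
polynomial ring $A'$ is stable, and
$$
(A')^G=A'\cap R^G[x^{-1}][z].
$$
Choose homogeneous elements $r_j\in R^G$ lifting a $k$-basis of $R^G/xR^G$.
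They form a basis of $R^G$ over $k[x]$. So each element of $R^G[x^{-1}][z]$ is
uniquely a finite sum $\sum_jr_jf_j$ with $f_j\in k[x,x^{-1},z]$.

By the claim, $k[x,t,y]/(x)$ embeds in $A'/xA'$, and the residues of the $r_j$
are linearly independent over it. Hence the $x$-adic order of $\sum_jr_jf_j$
is the least of the orders of the $f_j$ in $k[x,x^{-1},t,y]$. By Lemma
\ref{inv}, it follows that
$$
(A')^G=\bigoplus_jr_jB(\gamma).
$$
Restriction to the line $w=0$, $\xi=0$ is a $k[x]$-algebra homomorphism
$R^G\to k[x]$. Extend it to $R^G[x^{-1}][z]$ by fixing $z$. It then maps
$(A')^G$ onto $B(\gamma)$. Hence $(A')^G$ is not finitely generated.
\end{proof}

\end{document}
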